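\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ch}{\mathrm{char}}

\begin{document}

\title[The two-variable main conjecture at supersingular primes]{The two-variable main conjecture for semistable elliptic curves at supersingular primes}
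\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\bQ$ be a semistable elliptic curve of conductor $N$ and $p\geq 5$ a supersingular prime. Let $K$ be an imaginary quadratic field of discriminant prime to $N$ in which $p$ splits, and in which $2$ splits if $N$ is odd. We prove the signed, Greenberg and zeta element main conjectures for $E$ over the $\bZ_p^2$-extension of $K$. Nothing is assumed about the decomposition in $K$ of the primes dividing $N$, or about Tamagawa numbers. The main new step derives the upper bound for the Selmer group from the lower bound given by Eisenstein congruences, using level raising modulo $p^n$ in place of a two-variable Euler system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The proofs of Kato's cyclotomic main conjecture at nonordinary primes by Burungale--Skinner--Tian--Wan \cite{BSTW} and Castella--Liu--Wan \cite{CLW26} go through the $\bZ_p^2$-extension of an imaginary quadratic field $K$. In those works $K$ is auxiliary, and is chosen to suit the Eisenstein congruences of \cite{CLW}. Here $K$ is given in advance, and we prove the main conjecture over its $\bZ_p^2$-extension.

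\subsection{Main results}

Let $E/\bQ$ be an elliptic curve of conductor $N$, and let $p\geq 5$ be a prime of good supersingular reduction. Let $K$ be an imaginary quadratic field of discriminant $-D_K$ such that
\begin{equation}\label{spl}
\text{$(D_K,N)=1$ and $p=v\bar v$ splits in $K$.}\tag{spl}
\end{equation}
Write $\Gamma_K$ for the Galois group of the $\bZ_p^2$-extension $K_\infty/K$. Complex conjugation $c$ decomposes it into eigenspaces $\Gamma^+\times\Gamma^-$. Choose generators $\gamma^\pm$ of $\Gamma^\pm$, so that
\[
\Lambda:=\bZ_p[\![\Gamma_K]\!]=\bZ_p[\![X,Y]\!],\qquad X=\gamma^+-1,\quad Y=\gamma^--1.
\]
The cyclotomic line is $Y=0$ and the anticyclotomic line is $X=0$. Put $\Lambda^{\rm ur}=W(\overline{\bF}_p)[\![\Gamma_K]\!]$.

Let $\fX^\pm(E/K)$ be the Pontryagin dual of the Selmer group of $E$ over $K_\infty$ with Kobayashi's $\pm$-condition at both $v$ and $\bar v$. Let $\fX_{\rm Gr}(E/K)$ be the dual of the Selmer group that is relaxed at $v$ and strict at $\bar v$. The corresponding $p$-adic $L$-functions $\cL^\pm(E/K)\in\Lambda$ and $\cL_{\rm Gr}(E/K)\in\Lambda^{\rm ur}$ are the images under two regulator maps of a zeta element $\mathcal{Z}^\pm$ \cite[Thm.~1.14]{BSTW}. The following is \cite[Conjs.~1.16--1.18]{BSTW}. Part (iii) is the formulation in the style of Kato, and its subscripts record the local conditions at $v$ and $\bar v$.

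\begin{conj}\label{conj}
The modules below are $\Lambda$-torsion, and:
\begin{enumerate}
\item[(i)] $\ch_\Lambda\fX^\pm(E/K)=(\cL^\pm(E/K))$;
\item[(ii)] $\ch_\Lambda\bigl(\fX_{\rm Gr}(E/K)\bigr)\Lambda^{\rm ur}=(\cL_{\rm Gr}(E/K))$;
\item[(iii)] $\ch_\Lambda\fX_{{\rm str},\pm}(E/K)=\ch_\Lambda\bigl(\rH^1_{{\rm rel},\pm}(K,T_pE\otimes\Lambda)/\Lambda\mathcal{Z}^\pm\bigr)$.
\end{enumerate}
\end{conj}

\begin{thmintro}\label{thmA}
Let $E/\bQ$ be a semistable elliptic curve and $p\geq5$ a prime of good supersingular reduction. Suppose that $K$ satisfies \eqref{spl} and
\begin{equation}\label{two}
\text{$2$ splits in $K$ if $N$ is odd.}\tag{two}
\end{equation}
Then Conjecture~\ref{conj} holds for both signs.
\end{thmintro}

Most of the work goes into the next statement, whose proof uses no Euler system.

\begin{thmintro}\label{thmB}
In the setting of Theorem~\ref{thmA}, suppose that $\fX_{\rm Gr}(E/K)$ is torsion. Then for some $m\geq 0$,
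\[
(pXY)^m\cdot\cL_{\rm Gr}(E/K)\in\ch_\Lambda\bigl(\fX_{\rm Gr}(E/K)\bigr)\Lambda^{\rm ur}.
\]
\end{thmintro}

\subsection{Strategy of the proof}

For a newform $g$ of weight $2$, let $F_g$ be a characteristic power series of its Greenberg Selmer group, and let $L_g$ be its $p$-adic $L$-function. Write
\[
F_g/L_g=A_g/B_g
\]
in lowest terms. When the level of $g$ has a prime factor that is not split in $K$, the main theorem of \cite{CLW} says that $B_g$ depends only on the cyclotomic variable $X$. For special $K$ one removes $B_g$ by the vanishing of an anticyclotomic $\mu$-invariant. For general $K$ that invariant need not vanish, and we work with the numerator $A_g$ instead.

Given $g$, we construct newforms $g_n$ of higher level with $g_n\equiv g\pmod{p^n}$. The imprimitive versions of $F$ and $L$ both respect these congruences, and the Euler factors cancel in their ratio. This has two consequences.
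\begin{enumerate}
\item The theorem of \cite{CLW} passes from the $g_n$ to $g$, so the nonsplit prime is not needed.
\item A limit of the $A_{g_n}$ is a nonzero multiple of $A_g$, so a zero of $A_g$ persists as a nearby zero of $A_{g_n}$.
\end{enumerate}
The primitive Selmer group, on the other hand, is not stable under level raising. If one of the new primes is well chosen, its dimension at the new zero is smaller than at the old one. This dimension is positive at every zero of $A_g$, so an infinite descent excludes all zeros at which such a prime can be found. That proves Theorem~\ref{thmB}. It follows that $F_g/L_g$ is determined by its restriction to the cyclotomic line, where Kobayashi's main conjecture for $E$ and its twist by $K$ shows it to be a unit.

\subsection{Applications}

Theorem~\ref{thmA} specialises to every $\bZ_p$-extension of $K$. Let $\Sigma$ be the set of primes dividing $N$, and let $P_\Sigma\in\Lambda$ be the product of the Euler polynomials of $E/K$ at the primes above $\Sigma$.

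\begin{corintro}\label{corC}
In the setting of Theorem~\ref{thmA}, let $K'/K$ be any $\bZ_p$-extension. After extension of scalars to $W(\overline\bF_p)$, the Fitting ideal of the dual $\Sigma$-imprimitive Greenberg Selmer group of $E$ over $K'$ is generated by the image of $P_\Sigma\cdot\cL_{\rm Gr}(E/K)$. In particular, this dual is torsion exactly when that image is nonzero.
\end{corintro}

If $K'$ is anticyclotomic and the primes dividing $N$ split in $K$, this is the imprimitive form of the main conjecture for the Bertolini--Darmon--Prasanna $p$-adic $L$-function.

\subsection{Relation to prior work}

At ordinary primes, two-variable main conjectures are proved under various hypotheses in \cite{SU,BCS}. At supersingular primes, the arguments of \cite{BSTW} and \cite[\S5]{CLW26} give Conjecture~\ref{conj} for the fields used there as auxiliary data. For those fields some prime dividing $N$ is nonsplit, and the nonsplit primes satisfy a root number condition or a ramification condition on $E[p]$. These requirements exclude all fields satisfying the classical Heegner hypothesis, and all fields in which a prime $\ell\mid N$ with $E[p]$ unramified at $\ell$ is inert. Theorem~\ref{thmA} imposes none of them.

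The deep inputs of the proof are the divisibility of \cite{CLW}, the zeta element of \cite{BSTW}, the cyclotomic upper bound of Kato and Kobayashi \cite{Kato,Kob}, and Hsieh's $\mu=0$ theorem \cite{Hsieh}. Several of the tools are also borrowed. The lifting method of \S\ref{ss:lift} is Ramakrishna's \cite{Ram}. It was applied to representations modulo $p^n$ in \cite{KLR}, and our local conditions at the old primes follow \cite{FKP}. Sweeting \cite{Sw}, extending W.~Zhang \cite{Zh}, combined level raising modulo $p^n$ with main conjectures. Passing a main conjecture to a $p$-adic limit of newforms is as in Skinner \cite{Sk}, and lowering a Selmer rank by changing one local condition goes back to \cite{BD,MR}. What is added here is the descent on the zeros of $A_g$.

\subsection{Remarks on the hypotheses}

We do not prove Conjecture~\ref{conj} in full. Semistability and \eqref{two} are inherited from \cite{CLW}, and level raising does not remove them. The condition $p\geq 5$ is used in \S\S\ref{ss:Lp}, \ref{ss:lift} and \ref{ss:rank}.

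\section{Preliminaries}

\subsection{Modular forms}\label{ss:forms}

We need to allow a quadratic twist. Let $E_0/\bQ$ be semistable of conductor $N_0$, with good supersingular reduction at $p\geq5$, and let $K$ satisfy \eqref{spl} and \eqref{two} for $N_0$. Let $\eta$ be a Dirichlet character with $\eta^2=1$, whose conductor $N_\eta$ is prime to $pN_0$ and divisible only by primes split in $K$. Put $E=E_0\otimes\eta$ and let $f$ be its newform.

The representation $\bar\rho=E_0[p]$ is irreducible on the inertia group at $p$. It is onto $\GL_2(\bF_p)$ because $E_0$ is semistable (\cite{Se72}, \cite[Prop.~2.1]{Ed}). Since $p\geq5$, every lift of $\bar\rho$ to $\bZ_p$ whose determinant is the cyclotomic character $\varepsilon$ is onto $\GL_2(\bZ_p)$.

Fix an embedding $\overline\bQ\hookrightarrow\overline\bQ_p$ inducing $v$. Let $\cC$ be the set of newforms $g=g_0\otimes\eta$, where $g_0\in S_2(\Gamma_0(M))$ is a newform such that:
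\begin{itemize}
\item $M$ is a squarefree multiple of $N_0$ prime to $pD_KN_\eta$;
\item $g_0$ has Fourier coefficients in $\bZ_p$ and residual representation $\bar\rho$.
\end{itemize}
Thus $f\in\cC$. For $g\in\cC$ we write $N_g$ for the level, and $\rho_g$ for the Galois representation of determinant $\varepsilon$ on the lattice $T_g\cong\bZ_p^2$. The notation $a\sim b$ means that $a$ and $b$ differ by a unit.

\subsection{Selmer groups}

Put $\mathbf T_g=T_g\otimes\Lambda$ and $\mathbf M_g=\mathbf T_g\otimes_\Lambda\Lambda^\vee$, where $G_K$ acts on $\Lambda$ by the inverse of the tautological character. Following \cite{CLW}, let $\fX_g$ be the Pontryagin dual of
\[
\ker\Bigl\{\rH^1(K,\mathbf M_g)\longrightarrow \rH^1(K_{\bar v},\mathbf M_g)\times\prod_{w\nmid p}\rH^1(I_w,\mathbf M_g)\Bigr\}.
\]
(The strict and unramified conditions at $\bar v$ agree, as $\mathbf M_g^{I_{\bar v}}=0$.) Let $F_g$ generate $\ch_\Lambda\fX_g$, with $F_g=0$ if $\fX_g$ is not torsion. Then $(F_f)=\ch_\Lambda\fX_{\rm Gr}(E/K)$.

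Let $\Sigma$ be a finite set of primes not dividing $pD_K$ that contains the primes dividing $N_g$. Define $\fX_g^\Sigma$ by dropping the conditions above $\Sigma$, and put $P_\Sigma(g)=\prod_{w\mid\ell\in\Sigma}P_w(g)$. Here $P_w(g)\in\Lambda$ interpolates the Euler polynomial of $L(g/K,\chi,1)$ at $w$. It is a polynomial over $\bZ_p$, of degree at most $2$ and constant term $1$, in a Frobenius element of $w$ in $\Gamma_K$. By \cite[Cor.~2.3, Prop.~2.4]{GV} in its two-variable form (cf.\ \cite[\S3]{SU}),
\begin{equation}\label{GV}
\ch_\Lambda\fX_g^\Sigma=\bigl(F_g\,P_\Sigma(g)\bigr).
\end{equation}

\begin{lem}\label{alg}
The module $\fX_g^\Sigma$ is the cokernel of a square matrix over $\Lambda$. Consequently, if $g,g'\in\cC$ satisfy $\rho_g\equiv\rho_{g'}\pmod{p^n}$ and $\Sigma$ contains the primes dividing $N_gN_{g'}$, then
\[
F_gP_\Sigma(g)\sim F_{g'}P_\Sigma(g')\quad\text{in }\Lambda/p^n.
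\]
\end{lem}

\begin{proof}
Let $G_{K,\Sigma}$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and $p$. Consider the perfect complex
\[
C={\rm Cone}\bigl(\mathbf R\Gamma(G_{K,\Sigma},\mathbf T_g)\to\mathbf R\Gamma(K_{\bar v},\mathbf T_g)\bigr)[-1].
\]
Since $\bar\rho|_{G_{\bQ_p}}$ is irreducible, the reduction of $C$ modulo the maximal ideal has cohomology only in degrees $1$ and $2$. The global and local Euler characteristics are both $-2$. Hence $C\simeq[\Lambda^s\to\Lambda^s]$ for some $s$, and $\fX_g^\Sigma=\rH^1(C\otimes_\Lambda\Lambda^\vee)^\vee$ is the cokernel of the transposed matrix. Its Fitting ideal is therefore the ideal \eqref{GV}. By irreducibility again, $\fX_g^\Sigma/p^n$ is dual to the Selmer group of $\mathbf M_g[p^n]$, which depends only on $T_g/p^n$.
\end{proof}

A \emph{point} is a continuous homomorphism $x:\Lambda\to\cO$, where $\cO$ is the ring of integers of a finite extension of $\bQ_p$. We write $a(x)$ for $x(a)$. Put
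\[
T_{g,x}=\mathbf T_g\otimes_{\Lambda,x}\cO=T_g\otimes\chi_x,\qquad V_{g,x}=T_{g,x}[1/p].
\]
Let $\Sel(g,x)\subset\rH^1(K,V_{g,x})$ consist of the classes that are trivial at $\bar v$ and unramified at all $w\nmid p$. Let $\Sel^*(g,x)\subset\rH^1(K,V_{g,x}^*(1))$ be defined in the same way, with $v$ in place of $\bar v$. These are dual Selmer groups. In the Greenberg--Wiles formula, $v$ contributes $2$, the complex place contributes $-2$, and all other places contribute $0$. So we may put
\[
r(g,x):=\dim\Sel(g,x)=\dim\Sel^*(g,x).
\]

\begin{lem}\label{control}
If $F_g(x)=0$, then $r(g,x)\geq1$.
\end{lem}

\begin{proof}
The prime $\mathfrak q=\ker x$ lies in the support of $\fX_g$, so $\fX_g/\mathfrak q$ is infinite. We have $\rH^1(K,\mathbf M_g[\mathfrak q])=\rH^1(K,\mathbf M_g)[\mathfrak q]$, and likewise over $K_{\bar v}$, because the groups $\rH^0$ vanish. For $w\nmid p$, the map $\rH^1(I_w,\mathbf M_g[\mathfrak q])\to\rH^1(I_w,\mathbf M_g)$ is injective: $I_w$ acts trivially on $\Lambda^\vee$, and the divisible group $\Lambda^\vee[\mathfrak q]$ is a direct summand of $\Lambda^\vee$. Thus the Selmer group of $\mathbf M_g[\mathfrak q]$ is dual to $\fX_g/\mathfrak q$. Its Tate module is nonzero and embeds in $\Sel(g,x)$.
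\end{proof}

\subsection{$p$-adic $L$-functions}\label{ss:Lp}

Let $L_g$ be the Greenberg $p$-adic $L$-function of $g/K$ \cite{CLW,BSTW}, so that $L_f=\cL_{\rm Gr}(E/K)$. It is nonzero, since some of the values that it interpolates are absolutely convergent Euler products.

Let $\mathbf h_v$ be the canonical CM Hida family of $K$. Up to a unit, $L_g$ is Hida's Rankin--Selberg $p$-adic $L$-function of $(\mathbf h_v,g)$ multiplied by the class number of $K$ and an anticyclotomic Katz $p$-adic $L$-function. The product of these last two factors generates the same ideal as the congruence power series $H_v$ of $\mathbf h_v$ (\cite[Thm.~4.20]{BSTW}; see also \cite[\S\S4.1, 5.4]{CLW26}). We may therefore take $L_g$ to be $H_v$ times Hida's function, which lies in $\Lambda$.

\begin{lem}\label{an}
For $g,g'$ and $\Sigma$ as in Lemma~\ref{alg}, we have $L_gP_\Sigma(g)\sim L_{g'}P_\Sigma(g')$ in $\Lambda/p^n$.
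\end{lem}

\begin{proof}
Let $g^\Sigma$ be obtained from $g$ by deleting the Fourier coefficients whose index has a prime factor in $\Sigma$. Choose $J$, equal to $D_K$ times a product of positive powers of the primes in $\Sigma$, such that $g^\Sigma$ and $g'^\Sigma$ have level $J$. We have $a_\ell(g)\equiv a_\ell(g')\pmod{p^n}$ for $\ell\notin\Sigma\cup\{p\}$. This also holds for $\ell=p$. Indeed, $T_g/p^n$ has a unique finite flat model over $\bZ_p$ by Raynaud's theorem, and $a_p(g)$ is the trace of Frobenius on its Dieudonn\'e module. Hence $g^\Sigma\equiv g'^\Sigma\pmod{p^n}$.

Hida's construction \cite[Thm.~5.1]{Hida} applies to any cusp form of level $J$. One applies the Fricke involution, twists by characters of $p$-power conductor, and multiplies by an Eisenstein measure. One then takes the ordinary projection, traces down to tame level $D_K$, and extracts the coefficient of $\mathbf h_v$. Every step is linear. As $p\nmid J$, every step is integral except the last, whose denominator divides $H_v$. (The smoothing factor of the Eisenstein measure is a unit if its parameter is taken to be an inert prime $\equiv 1\bmod p$.) Multiplying by $H_v$ gives a $\bZ_p$-linear map
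\[
\mathcal D_J:S_2(\Gamma_0(J),\bZ_p)\longrightarrow\Lambda.
\]
The Rankin product of $g^\Sigma$ with a specialisation of $\mathbf h_v$ is the $L$-function with the Euler factors at $\Sigma$ removed. So the interpolation formula gives $\mathcal D_J(g^\Sigma)\sim L_gP_\Sigma(g)$, and similarly for $g'$.
\end{proof}

We quote two results about $L_g$.

\begin{thm}[Castella--Liu--Wan]\label{CLW}
Let $g\in\cC$, and suppose that some prime dividing $N_g$ is inert in $K$. Then $B\cdot F_g\in L_g\Lambda$ for some nonzero $B\in\bZ_p[\![X]\!]$.
\end{thm}

This is the main theorem of \cite[\S8.2]{CLW}, applied to $g_0$ with the Hecke character $\xi$ of that paper twisted by $\eta\circ{\rm N}_{K/\bQ}$. For $\eta=1$ it is restated in this form in \cite[Thm.~5.3]{CLW26}.

\begin{thm}[Hsieh]\label{Hs}
If every prime dividing $2N_f$ splits in $K$, then $L_f(0,Y)\not\equiv0\pmod p$.
\end{thm}

Indeed, $L_f(0,Y)$ is a unit times the square of the Bertolini--Darmon--Prasanna $p$-adic $L$-function \cite[Prop.~4.4]{CLW26}, whose $\mu$-invariant vanishes by \cite[Thm.~B]{Hsieh}.

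\subsection{Signed main conjectures}

Let $F^\pm(E/K)$ generate $\ch_\Lambda\fX^\pm(E/K)$. Let $F^\pm(E)\in\bZ_p[\![X]\!]$ be a characteristic power series of Kobayashi's signed Selmer group over the cyclotomic $\bZ_p$-extension of $\bQ$, and let $\cL^\pm(E)$ be Pollack's $p$-adic $L$-function. Write $E^K$ for the quadratic twist of $E$ by $K$. The $p$-adic representations of $E$ and $E^K$ are surjective, so \cite[Thm.~4.1]{Kob}, which rests on \cite{Kato}, gives
\begin{equation}\label{Kob}
F^\pm(E')\mid\cL^\pm(E')\neq0\qquad\text{for }E'\in\{E,E^K\}.
\end{equation}

\begin{prop}\label{signed}
The elements $F^\pm(E/K)$ and $F_f$ are nonzero, and the three parts of Conjecture~\ref{conj} are equivalent. Moreover,
\begin{gather}
F_f/L_f\sim F^\pm(E/K)/\cL^\pm(E/K),\label{ratio}\\
\cL^\pm(E/K)|_{Y=0}\sim\cL^\pm(E)\cL^\pm(E^K),\qquad F^\pm(E/K)|_{Y=0}\sim F^\pm(E)F^\pm(E^K).\label{cyc}
\end{gather}
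\end{prop}

\begin{proof}
The first relation in \eqref{cyc} is the cyclotomic factorisation used in \cite{BSTW}; see also \cite[Prop.~4.7]{CLW26}. For the second, let $w\mid p$. The complex $\mathbf R\Gamma(K_w,\mathbf T_f)$ is a free module of rank $2$ placed in degree $1$. The signed submodule is the kernel of a Coleman map to $\Lambda$, which is surjective because it reduces modulo $Y$ to Kobayashi's. So the signed submodule is a direct summand of rank $1$. As in Lemma~\ref{alg}, the dual $\Sigma$-imprimitive signed Selmer group is then presented by a square matrix. Modulo $Y$ this matrix presents the corresponding module over the cyclotomic $\bZ_p$-extension of $K$, which by Shapiro's lemma is the direct sum of the modules for $E$ and $E^K$. The Euler factors are nonzero modulo $Y$ and can be cancelled. This proves \eqref{cyc}, and $F^\pm(E/K)\neq0$ follows from \eqref{Kob}.

The remaining assertions are \cite[Prop.~1.19]{BSTW} and its proof. Poitou--Tate duality and the two reciprocity laws for $\mathcal Z^\pm$ show that $\fX_f$ is torsion, and identify each side of \eqref{ratio} with the quotient of the two ideals in Conjecture~\ref{conj}(iii).
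\end{proof}

\section{Level raising}

\subsection{Congruences modulo $p^n$}\label{ss:lift}

Let $g=g_0\otimes\eta\in\cC$. A prime $q\nmid pD_KN_g$ is \emph{$n$-admissible} for $g$ if $q\not\equiv\pm1\pmod p$ and $\rho_{g_0}({\rm Frob}_q)$ is conjugate to ${\rm diag}(q,1)$ modulo $p^n$. Frobenius elements are arithmetic.

\begin{prop}\label{lift}
There are constants $n_0$ and $m_0$, depending on $g$, with the following property. Let $n\geq n_0$, and let $Q'$ be empty or consist of one $n$-admissible prime. Then there is a set $Q$ of $n$-admissible primes, disjoint from $Q'$, and a form $g_n\in\cC$ of level $N_g\prod_{q\in Q\cup Q'}q$, such that:
\begin{enumerate}
\item[(i)] $1\leq\#Q\leq m_0$, and every $q\in Q$ is inert in $K$ and satisfies $q^{p-1}\not\equiv1\pmod{p^2}$;
\item[(ii)] $\rho_{g_n}\equiv\rho_g\pmod{p^n}$, and $T_{g_n}\cong T_g$ as $G_{\bQ_\ell}$-modules for $\ell\mid N_{g_0}$;
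\item[(iii)] for $q\in Q\cup Q'$, the $G_{\bQ_q}$-module $T_{g_n}\otimes\eta$ is a ramified extension of $\bZ_p$ by $\bZ_p(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\rho=\rho_{g_0}$ and $W={\rm ad}^0\bar\rho$. All lifts below have determinant $\varepsilon$.

\emph{Local conditions.} For each relevant prime $\ell$ we give a closed set $\mathcal Y_\ell$ of lifts of $\bar\rho|_{G_{\bQ_\ell}}$ to $\bZ_p$ and a subspace $\mathcal N_\ell\subset\rH^1(\bQ_\ell,W)$ with two properties. First, $\rho\bmod p^n$ lies in $\mathcal Y_\ell\bmod p^n$. Second, for $m\geq n$ the fibres of $\mathcal Y_\ell\bmod p^{m+1}\to\mathcal Y_\ell\bmod p^m$ are torsors under the cocycles with class in $\mathcal N_\ell$.

At $p$ take the flat lifts. At an $n$-admissible prime $q$ take the lifts conjugate to $\left(\begin{smallmatrix}\varepsilon&*\\0&1\end{smallmatrix}\right)$. These conditions are smooth \cite{Ram}. We have $\dim\mathcal N_p=h^0(\bQ_p,W)+1$, and $\mathcal N_q$ is a line complementary to the unramified line in $\rH^1(\bQ_q,W)$.

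Let $\ell\mid N_{g_0}$. Then $\rho|_{G_{\bQ_\ell}}$ is a nonsplit extension of two distinct characters, so its centraliser consists of scalars. Evaluation on topological generators embeds the set of lifts in some $\bZ_p^k$. The orbit of $\rho|_{G_{\bQ_\ell}}$ under a small open subgroup of ${\rm PGL}_2(\bZ_p)$ is a compact submanifold of dimension $3$. Let $\mathcal Y_\ell$ be the set of its elements that are congruent to $\rho$ modulo $p^n$. For large $n$, this is the graph, over a ball in the saturated tangent lattice, of an analytic map with derivative divisible by $p$. So the fibres above are torsors under a fixed $3$-dimensional space of cocycles. This space contains the coboundaries, since $\mathcal Y_\ell$ is stable under conjugation by matrices $\equiv1\bmod p^n$. Its image $\mathcal N_\ell$ has dimension $h^0(\bQ_\ell,W)$ and does not depend on $n$.

For a finite set $R$ of $n$-admissible primes, let $\mathcal S_R\subset\rH^1(\bQ,W)$ be the Selmer group defined by $\mathcal N_\ell$ for $\ell\mid pN_{g_0}$ and for $\ell\in R$, and by the unramified condition elsewhere. Let $\mathcal S_R^*\subset\rH^1(\bQ,W(1))$ be its dual. Since $\bar\rho$ is odd, the Greenberg--Wiles formula gives $\dim\mathcal S_R=\dim\mathcal S_R^*$.

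\emph{Choice of $Q$.} Fix $a\in\bZ_p^\times$ with $a\not\equiv\pm1\pmod p$ and $a^{p-1}\not\equiv1\pmod{p^2}$. The only quadratic subfield of the field $\bQ(\rho)$ cut out by $\rho$ is ramified at $p$. So there is $\sigma\in G_\bQ$, nontrivial on $K$, with $\rho(\sigma)={\rm diag}(a,1)$. Almost all primes with Frobenius close to such a $\sigma$ are $n$-admissible and satisfy the conditions in (i). Start with $R$ consisting of $Q'$ and one such prime. Then $\dim\mathcal S_R\leq\dim\mathcal S_\emptyset+2$.

Suppose that $h\in\mathcal S_R$ and $\phi\in\mathcal S_R^*$ are nonzero. The group $\rH^1(\GL_2(\bZ_p),W(1))$ vanishes by the action of the centre. The group $\rH^1(\GL_2(\bZ_p),W)$ vanishes because, for $p\geq5$, we have $\rH^1(\GL_2(\bF_p),W)=0$ and ${\rm PGL}_2(\bZ/p^2)\to{\rm PGL}_2(\bF_p)$ does not split. Hence $h$ and $\phi$ are nonzero on $H=G_{K\bQ(\rho)}$. As $W$ and $W(1)$ are irreducible and not isomorphic, $(h,\phi)(H)=W\oplus W(1)$. After multiplying $\sigma$ by an element of $H$, we have $h(\sigma)\notin(\sigma-1)W$ and $\phi(\sigma)\notin(\sigma-1)W(1)$.

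Chebotarev's theorem now gives a prime $q$ of the required kind at which $h$ and $\phi$ are both locally nonzero. By global reciprocity against $\phi$, relaxing the condition at $q$ does not enlarge $\mathcal S_R$. So $\mathcal S_{R\cup\{q\}}$ is the kernel of localisation at $q$ on $\mathcal S_R$, which does not contain $h$. After at most $\dim\mathcal S_\emptyset+2$ such steps we reach a set $R=Q\cup Q'$ with $\mathcal S_R^*=0$.

\emph{Lifting.} Let $G$ be the Galois group of the maximal extension of $\bQ$ unramified outside $pN_{g_0}\infty$ and $R$. Since $\mathcal S_R^*=0$, Poitou--Tate duality shows that $\rH^2(G,W)\to\bigoplus_\ell\rH^2(\bQ_\ell,W)$ is injective and that $\rH^1(G,W)\to\bigoplus_\ell\rH^1(\bQ_\ell,W)/\mathcal N_\ell$ is surjective. Thus for $m\geq n$, a representation of $G$ modulo $p^m$ that satisfies the local conditions lifts modulo $p^{m+1}$, and the lift can be adjusted to satisfy them again. Starting from $\rho\bmod p^n$, we obtain $\rho':G\to\GL_2(\bZ_p)$ whose restrictions lie in the sets $\mathcal Y_\ell$.

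By the modularity lifting theorem \cite{Wiles,Diamond}, $\rho'$ comes from a newform of weight $2$, trivial character and level prime to $p$. It is ramified at each $q\in R$, since otherwise $a_q=q+1$, against the Weil bound. By local--global compatibility its level is $N_{g_0}\prod_{q\in R}q$. We take $g_n$ to be its twist by $\eta$.
\end{proof}

\subsection{Passing to the limit}

For $g\in\cC$ with $F_g\neq0$, write $F_g/L_g=A_g/B_g$ with $A_g,B_g\in\Lambda$ coprime.

\begin{prop}\label{limit}
Let $g\in\cC$ with $F_g\neq0$. Let the forms $g_n$ be given by Proposition~\ref{lift}, either with $Q'=\emptyset$ for all $n$, or with $Q'=\{\ell_n\}$, where $\ell_n=\fl_n\bar\fl_n$ splits in $K$ and the Frobenius elements of the $\fl_n$ converge in $\Gamma_K$ to some $\gamma\neq1$. Then $F_{g_n}\neq0$ for large $n$. After passing to a subsequence and multiplying by units,
\[
A_{g_n}\longrightarrow A_g\cdot C\qquad\text{for some nonzero }C\in\bZ_p[\![X]\!].
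\]
Moreover, $B_g$ is a unit times an element of $\bZ_p[\![X]\!]$.
\end{prop}

\begin{proof}
Let $\Sigma_n$ be the set of primes dividing $N_{g_n}$. By Lemmas~\ref{alg} and \ref{an}, after multiplying $F_{g_n}$ and $L_{g_n}$ by units,
\begin{equation}\label{congr}
F_{g_n}P_{\Sigma_n}(g_n)\equiv F_gP_{\Sigma_n}(g),\qquad L_{g_n}P_{\Sigma_n}(g_n)\equiv L_gP_{\Sigma_n}(g)\pmod{p^n}.
\end{equation}
The element $P_{\Sigma_n}(g)$ is nonzero modulo $p$, so $F_{g_n}\neq0$ for large $n$.

The sets $\Sigma_n$ have bounded size. For $q\in Q$, the Frobenius element of $q\cO_K$ in $\Gamma_K$ is a generator of $\Gamma^+$, by Proposition~\ref{lift}(i). Along a subsequence, each factor of $P_{\Sigma_n}(g)$ therefore converges to a polynomial with constant term $1$ in a nontrivial element of $\Gamma_K$. Hence $P_{\Sigma_n}(g)\to P$ for some $P\neq0$.

Since $Q\neq\emptyset$, Theorem~\ref{CLW} applies to $g_n$, and we may take $B_{g_n}\in\bZ_p[\![X]\!]$. As $\Lambda$ is compact, we may assume that $A_{g_n}\to A_\infty$ and $B_{g_n}\to B_\infty\in\bZ_p[\![X]\!]$, and that the quotients $L_{g_n}P_{\Sigma_n}(g_n)/B_{g_n}\in\Lambda$ converge. Then \eqref{congr} shows that $B_\infty$ divides $L_gP$, so $B_\infty\neq0$. It also shows that $A_\infty L_gP=B_\infty F_gP$, that is, $A_\infty B_g=B_\infty A_g$. By coprimality, $B_\infty=B_gC$ and $A_\infty=A_gC$ for some $C\in\Lambda$. Finally, prime elements of $\bZ_p[\![X]\!]$ remain prime in $\Lambda$. So the divisors $B_g$ and $C$ of $B_\infty$ lie in $\bZ_p[\![X]\!]$ up to units.
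\end{proof}

From now on we take $B_g\in\bZ_p[\![X]\!]$.

\section{The upper bound}

In this section $\eta=1$.

\subsection{Good zeros}

Let $\gamma\in\Gamma_K$ be nontrivial, and write $\gamma=\gamma_0^{p^j}$ with $\gamma_0\notin\Gamma_K^p$. The \emph{$\gamma$-line} through a point $x$ is the set of points $y$ with $\chi_y(\gamma_0)=\chi_x(\gamma_0)$. If $(\gamma_0,\delta)$ is a basis of $\Gamma_K$, this line is the open unit disc in the coordinate $Z$ defined by $\chi_y(\delta)=\chi_x(\delta)(1+Z)$. Elements of $\Lambda$ restrict to power series in $\cO[\![Z]\!]$.

\begin{defn}
A \emph{good zero} of $A\in\Lambda$ is a pair $(x,\gamma)$ such that
\[
A(x)=0,\qquad\chi_x(\gamma)=1,\qquad\chi_x(\gamma^c)\neq1,
\]
and $A$ does not vanish identically on the $\gamma$-line through $x$.
\end{defn}

For such a pair $\chi_x^c\neq\chi_x^{\pm1}$, so $X(x)\neq0$ and $Y(x)\neq0$.

\begin{lem}\label{good}
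If $A\in\Lambda$ is nonzero and has an irreducible factor $a$ that does not divide $pXY$, then $A$ has a good zero.
\end{lem}

\begin{proof}
Write $A=p^\mu A_0$ with $p\nmid A_0$. Call $\gamma=\gamma_0^{p^j}$ \emph{transverse} if $\gamma_0-1$ does not divide $A_0$ in $\Lambda/p$. In that case $A$ does not vanish identically on any $\gamma$-line. The elements that are not transverse lie in finitely many subgroups of rank one, because $\Lambda/p$ is a unique factorisation domain.

Fix a transverse $\gamma_0$ outside $\Gamma_K^p\cup\Gamma^+\cup\Gamma^-$. For each $\zeta\in\mu_{p^\infty}$, the restriction of $a$ to the line $\chi(\gamma_0)=\zeta$ is a nonunit with nonzero reduction, so it has a zero. The element $a$ has only finitely many zeros with $XY=0$. For some $\zeta$, say of order $p^j$, we thus find a zero $x$ of $a$ on this line with $X(x)Y(x)\neq0$.

If $\chi_x(\gamma_0^c)^{p^j}\neq1$, take $\gamma=\gamma_0^{p^j}$. Otherwise $\chi_x$ has finite order, since $\gamma_0$ and $\gamma_0^c$ generate an open subgroup. If its kernel were stable under $c$, then $c$ would act by $\pm1$ on the cyclic $p$-group $\chi_x(\Gamma_K)$, giving $X(x)Y(x)=0$. So the set of $\gamma\in\ker\chi_x$ with $\gamma^c\notin\ker\chi_x$ is open and nonempty. It therefore contains a transverse element.
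\end{proof}

\subsection{Lowering the Selmer rank}\label{ss:rank}

\begin{prop}\label{descent}
Let $g\in\cC$ with $F_g\neq0$, and let $(x,\gamma)$ be a good zero of $A_g$. Then there are $g'\in\cC$ with $F_{g'}\neq0$ and a good zero $(x',\gamma')$ of $A_{g'}$ such that $r(g',x')<r(g,x)$.
\end{prop}

\begin{proof}
Put $T=T_{g,x}$, $V=V_{g,x}$ and $r=r(g,x)$. Since $A_g\mid F_g$, Lemma~\ref{control} gives $r\geq1$. Choose nonzero integral classes $b\in\Sel(g,x)$ and $d\in\Sel^*(g,x)$.

\emph{Step 1: choice of the split primes.} Let $\Omega$ be the compositum of $K_\infty$ and the field cut out by $\rho_g$. As $\SL_2(\bZ_p)$ is perfect, ${\rm Gal}(\Omega/K)$ is the fibre product of $\GL_2(\bZ_p)$ and $\Gamma_K$ over the Galois group of the cyclotomic $\bZ_p$-extension. So there is $\tau\in G_K$ with image $\gamma$ in $\Gamma_K$ and
\[
\rho_g(\tau)={\rm diag}(\varepsilon(\tau),1),\qquad\varepsilon(\tau)\not\equiv\pm1\pmod p.
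\]
Because $\chi_x(\gamma)=1$, the $\tau$-coinvariants of $T$ and of $T^*(1)=T_g\otimes\chi_x^{-1}$ are free of rank one.

The central element $(-1,1)$ of ${\rm Gal}(\Omega/K)$ acts by $-1$ on $V$ and on $V^*(1)$. Hence $b$ and $d$ restrict to nonzero homomorphisms on $G_\Omega$. Their images span $V$ and $V^*(1)$, by irreducibility. The images of $b(\tau h)$ and $d(\tau h)$ in the coinvariants are thus nonconstant affine functions of $h\in G_\Omega$, with values in torsion-free groups. Replacing $\tau$ by a suitable $\tau h$, we may assume that
\begin{equation}\label{nonzero}
b(\tau)\notin(\tau-1)V,\qquad d(\tau)\notin(\tau-1)V^*(1).
\end{equation}

Choose split primes $\ell_n=\fl_n\bar\fl_n$ whose Frobenius elements at $\fl_n$ converge to $\tau$ in the extension of $\Omega$ cut out by $b$ and $d$, fast enough that $\ell_n$ is $n$-admissible. Let $\gamma_n\in\Gamma_K$ be the Frobenius element of $\fl_n$, so that $\gamma_n\to\gamma$. Let $g_n$ be given by Proposition~\ref{lift} with $Q'=\{\ell_n\}$, and write $Q_n$ for the set $Q$. By Proposition~\ref{limit} we may assume that $A_{g_n}\to A_gC$, with $C\in\bZ_p[\![X]\!]$ nonzero.

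\emph{Step 2: the zero persists.} Write $\gamma=\gamma_0^{p^j}$, and complete $\gamma_0$ to a basis $(\gamma_0,\delta)$ of $\Gamma_K$. For large $n$ we have $\gamma_n=\gamma_{0,n}^{p^j}$ with $\gamma_{0,n}\to\gamma_0$. Let $a_n\in\cO[\![Z]\!]$ be the restriction of $A_{g_n}$ to the line
\[
\chi(\gamma_{0,n})=\chi_x(\gamma_0),\qquad\chi(\delta)=\chi_x(\delta)(1+Z).
\]
Every character on this line is trivial on $\gamma_n$.

The series $a_n$ converge coefficientwise to the restriction $a$ of $A_gC$ to the $\gamma$-line through $x$. The function $X$ is not constant on that line, since $\gamma\notin\Gamma^+$. Hence $a\neq0$, while $a(0)=0$. By the theory of Newton polygons, $a_n$ has a root $z_n\to0$ of degree at most ${\rm ord}_{Z=0}\,a$ over $\cO[1/p]$. There are finitely many extensions of bounded degree, so after enlarging $\cO$ we have $z_n\in\cO$ for all $n$. The corresponding points $x_n$ converge to $x$. For large $n$, the pair $(x_n,\gamma_n)$ is a good zero of $A_{g_n}$.

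\emph{Step 3: the rank drops.} Suppose that $r(g_n,x_n)\geq r$ for infinitely many $n$. Let $\varpi$ be a uniformiser of $\cO$, and put $\nu=\#(\cO/\varpi)$. Fix $k\geq1$ and take such an $n$, large in terms of $k$. Below, \emph{bounded} means killed by a power of $p$ that is independent of $k$ and $n$.

Put $T_n=T_{g_n,x_n}$, so that $T_n/\varpi^k=T/\varpi^k$. The integral classes in $\Sel(g_n,x_n)$ form a saturated submodule of the torsion-free module $\rH^1(K,T_n)$. Their image $U\subset\rH^1(K,T/\varpi^k)$ is therefore free of rank at least $r$ over $\cO/\varpi^k$. We examine the localisations of $u\in U$.
\begin{enumerate}
\item[(a)] At $\bar v$, the class $u$ is trivial, because $\rH^1(K_{\bar v},T_n)$ is torsion-free. For the same reason $d$ is trivial at $v$.
\item[(b)] At $w\mid N_g$, the restriction of $u$ to $I_w$ is bounded. Indeed, it comes from the torsion submodule of $\rH^1(I_w,T_n)$, and $\rH^1(I_w,T_n)\cong\rH^1(I_w,T)$ by Proposition~\ref{lift}(ii). At $w\nmid pN_{g_n}$, the class $u$ is unramified.
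\item[(c)] At $w=\bar\fl_n$ and at $w\mid q\in Q_n$, the whole group $\rH^1(K_w,T/\varpi^k)$ is bounded. To see this, put $\beta=\chi_x({\rm Frob}_w)$. Frobenius acts on $T/\varpi^k$ with eigenvalues $\beta\,{\rm N}w$ and $\beta$, and ${\rm N}w\not\equiv1\pmod p$, so the group is killed by $\beta-1$. For $w=\bar\fl_n$ we have $\beta\to\chi_x(\gamma^c)\neq1$. For $w\mid q$, the element ${\rm Frob}_w$ generates $\Gamma^+$, so $\beta-1$ has the same valuation as $X(x)\neq0$.
\item[(d)] At $w=\fl_n$, the character $\chi_{x_n}$ is trivial. By Proposition~\ref{lift}(iii), $T_n$ is then a nonsplit extension of $\cO$ by $\cO(1)$, and $\rH^1(K_w,T_n[1/p])=0$. Since $\rH^1(K_w,\cO)$ is torsion-free, all of $\rH^1(K_w,T_n)$ comes from $\cO(1)$. So in the local decomposition $T/\varpi^k=\cO(1)/\varpi^k\oplus\cO/\varpi^k$, the class $u$ lies in $\rH^1(K_w,\cO(1)/\varpi^k)\cong\cO/\varpi^k$.
\end{enumerate}

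The local Tate pairings of $u$ and $d$ sum to zero. By (a)--(c), the sum of the terms away from $\fl_n$ is bounded, and hence so is the term at $\fl_n$. The group in (d) pairs perfectly with the unramified classes of $T^*(1)/\varpi^k$. These classes form the module of $\tau$-coinvariants, in which $d$ localises to $d(\tau)$. By \eqref{nonzero}, the localisation of $u$ at $\fl_n$ is bounded.

Thus there is $e$, independent of $k$ and $n$, such that every class in $p^eU$ is trivial at $\bar v$, trivial on $I_w$ for all $w\nmid p$, and trivial at $\fl_n$. Let $\Sel(V/T)$ be defined by the first two conditions. It has corank $r$. The map $\rH^1(K,T/\varpi^k)\to\rH^1(K,V/T)$ is injective and sends $p^eU$ into $\Sel(V/T)[\varpi^k]$. After increasing $e$, the image lies in the divisible part. This means that
\[
p^eU\subset\mathcal H/\varpi^k\mathcal H,\qquad\mathcal H:=\Sel(g,x)\cap\rH^1(K,T)\cong\cO^r.
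\]
The localisation of $b\in\mathcal H$ at $\fl_n$ is the class of $b(\tau)$ in the coinvariants modulo $\varpi^k$. By \eqref{nonzero}, the kernel of localisation at $\fl_n$ on $\mathcal H/\varpi^k\mathcal H$ has order $O(\nu^{(r-1)k})$. But it contains $p^eU$, whose order is $\gg\nu^{rk}$. For large $k$ this is a contradiction.

Hence $(g',x',\gamma')=(g_n,x_n,\gamma_n)$ has the required properties for large $n$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{thmB}}

Take $\eta=1$. If $A_f$ had a good zero, Proposition~\ref{descent} would produce an infinite strictly decreasing sequence of nonnegative integers. So it has none, and Lemma~\ref{good} gives
\begin{equation}\label{A}
A_f\sim p^{m_1}X^{m_2}Y^{m_3}
\end{equation}
for some $m_i\geq0$. Since $A_fL_f=B_fF_f$, the theorem follows.\qed

\subsection{The cyclotomic line}

We need Kobayashi's main conjecture for the twists of a semistable curve. For twists ramified only at ordinary primes, it is \cite[Thm.~1.3]{BSTW}.

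\begin{prop}\label{twist}
Let $E_0$ be as in \S\ref{ss:forms}, and let $E=E_0\otimes\eta$, where $\eta^2=1$ and $N_\eta$ is prime to $pN_0$. Then $F^\pm(E)\sim\cL^\pm(E)$.
\end{prop}

\begin{proof}
For this proof only, let $K$ be an imaginary quadratic field in which all primes dividing $2pN_0N_\eta$ split. By Proposition~\ref{signed} we have $F_f\neq0$, so $B_f\in\bZ_p[\![X]\!]$ by Proposition~\ref{limit}. Since $B_f\mid L_f$, the constant $B_f(0)$ divides $L_f(0,Y)$. It is therefore a unit, by Theorem~\ref{Hs}. Hence $L_f\mid F_f$. Now \eqref{ratio} and \eqref{cyc} give
\[
\cL^\pm(E)\cL^\pm(E^K)\mid F^\pm(E)F^\pm(E^K).
\]
So both divisibilities in \eqref{Kob} are equalities up to units.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA} and Corollary~\ref{corC}}

Let $E$ and $K$ be as in Theorem~\ref{thmA}. By Proposition~\ref{signed} we have $F_f\neq0$, so \eqref{A} holds and $B_f\in\bZ_p[\![X]\!]$. Apply Proposition~\ref{twist} to $E$ and to $E^K$. Together with \eqref{cyc}, it shows that $F^\pm(E/K)$ and $\cL^\pm(E/K)$ generate the same nonzero ideal modulo $Y$. By \eqref{ratio},
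\[
A_f\cdot\cL^\pm(E/K)\sim B_f\cdot F^\pm(E/K),
\]
and setting $Y=0$ gives $A_f(X,0)\sim B_f\neq0$. Thus $m_3=0$ in \eqref{A}, and $A_f\sim B_f$. These two elements are coprime, so both are units. This is Conjecture~\ref{conj}(ii), and parts (i) and (iii) follow from Proposition~\ref{signed}.

For Corollary~\ref{corC}, the complex $C$ in the proof of Lemma~\ref{alg} commutes with base change along $\Lambda\to\bZ_p[\![{\rm Gal}(K'/K)]\!]$. The dual imprimitive Selmer group over $K'$ is therefore presented by the image of a square matrix whose determinant is $F_fP_\Sigma\sim L_fP_\Sigma$.\qed

\end{document}
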